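\documentclass[letterpaper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title{Series-Parallel Flow-Cut Gaps Exceed Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{pr}[thm]{Problem}
\newtheorem{ques}[thm]{Question}

\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\gZ}{\gamma_{\mathbb{Z}}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\sn}{\mathsf{n}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\begin{abstract}
We show that the flow-cut gap of graphs without $K_4$ minors lies between $2.0069$ and $3$, and that their integer flow-cut gap lies between $3$ and $5$. This disproves the conjectures of Gupta, Newman, Rabinovich and Sinclair and of Chekuri, Shepherd and Weibel that these gaps equal $2$. The first conjecture had been regarded as a theorem since 2008.
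\end{abstract}

\maketitle

\section{Introduction}

Sending many commodities through one network is a basic task in combinatorial optimization. Each edge has a capacity, each pair of vertices has a demand, and the demands must be met by paths that respect the capacities. This is impossible if some cut is crossed by more demand than capacity. The absence of such a cut does not guarantee a routing, even in $K_{2,3}$ \cite{OS}, so one asks how much extra capacity makes up the difference.

To be precise, an \emph{instance} on a graph $G$ with vertex set $V$ consists of nonnegative integer vectors $u$ (capacities) and $h$ (demands), indexed by the pairs in $V$, with $u$ supported on the edges of $G$. For a vector $z$ indexed by pairs and a set $X \subseteq V$, let $z[X]$ be the sum of $z$ over the pairs with exactly one element in $X$. The \emph{cut condition} is
$$ (u-h)[X] \geq 0 \quad \mbox{ for all } X \subseteq V. $$
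A \emph{routing with congestion $K$} gives nonnegative weights to the paths of $G$, so that the paths from $x$ to $y$ have total weight $h(xy)$ and the paths through an edge $ab$ have total weight at most $Ku(ab)$. It is \emph{integral} if the weights are integers.

We consider \emph{series-parallel} graphs, by which we mean graphs with no $K_4$ minor. Their \emph{flow-cut gap} $\gamma$ is the infimum of those $K$ for which every series-parallel instance with the cut condition has a routing with congestion $K$. The \emph{integer flow-cut gap} $\gZ$ is defined in the same way with integral routings. The number $\gamma$ is also the supremum of the distortions needed to embed series-parallel metrics into $L_1$ \cite[Theorem 3.2]{GNRS}.

\begin{ques}\label{ques:two}
Is $\gamma = 2$? Is $\gZ = 2$?
\end{ques}

Gupta, Newman, Rabinovich and Sinclair \cite{GNRS} proved $\gamma < 14$ and conjectured $\gamma = 2$. Lee and Raghavendra \cite{LR} proved $\gamma \geq 2$. This is the best earlier lower bound we know even for planar graphs, whose gap has only recently been shown to be finite \cite{OAIplanar}. Chakrabarti, Jaffe, Lee and Vincent \cite{CJLV} published the upper bound $\gamma \leq 2$, and the equality $\gamma = 2$ is still quoted as known \cite{AS, OAItw}. Chekuri, Shepherd and Weibel \cite{CSW} gave the bound $\gZ \leq 5$ and conjectured $\gZ = 2$.

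Both parts of Question \ref{ques:two} have a negative answer.

\begin{thm}\label{thm:main}
The flow-cut gaps of series-parallel graphs satisfy
$$ 2.0069 < \frac{171584}{85497} \leq \gamma \leq 3 \qquad \mbox{ and } \qquad 3 \leq \gZ \leq 5. $$
\end{thm}

In particular, Theorem \ref{thm:main} contradicts the upper bound of \cite{CJLV}. We have not traced the error in that paper. Our counterexample is explicit, and its verification, from Lemma \ref{lem:valid} to Proposition \ref{prop:lower}, can be read on its own and checked by hand. It also raises the lower bound for planar graphs above $2$. The bound $\gamma \leq 3$ improves on that of \cite{GNRS}, which is the best we know once \cite{CJLV} is set aside. The statement $\gZ \leq 5$ belongs to \cite{CSW}, and only its proof is new. To our knowledge the earlier proof rounds a fractional routing with congestion $2$, which need not exist. We do not determine the exact value of either gap.

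Section 2 proves Theorem \ref{thm:main}. The formulation of the integral upper bound, with a semigroup and integers on chords, is modeled on Sullivant's proof that binary graph models without $K_4$ minors are normal \cite{Sul}. There one completes the graph to a chordal graph, glues triangles along edges, and uses valid inequalities of a cone to give integer values to the added coordinates. For the lower bounds we glue valid inequalities along edges, so that the shared coordinate is eliminated. For the integral upper bound we put an integer, possibly negative, on each chord, until what is left is a lattice point in the cone of a triangle. Section 3 lists some questions that remain.

\section{The Proof}

We begin by expressing routability in terms of a semigroup and its cone. Next comes the counterexample, then two lifting lemmas for integral routings and an embedding lemma for fractional ones. These are assembled at the end of the section.

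Let $e_{xy} = e_{yx}$ be the unit vector of the pair $xy$, and put $e_{xx} = 0$. Let $\cS$ be the semigroup generated by all the $e_{xy}$ and all the \emph{triangle vectors} $e_{xv} + e_{vy} - e_{xy}$. Adding two triangle vectors shows that $e_{xa} + e_{ab} + e_{by} - e_{xy} \in \cS$, also when some of these vertices coincide. The next lemma is the familiar operation of splitting off.

\begin{lemma}\label{lem:semigroup}
If $c$ and $h$ are nonnegative integer vectors and $c - h \in \cS$, then $h$ has an integral routing within the capacities $c$.
\end{lemma}

\begin{proof}
View $c$ as a multigraph, so that we seek edge-disjoint paths. Use induction on the number of triangle vectors in an expression for $c-h$. If there are none, then $c \geq h$. If $e_{xv} + e_{vy} - e_{xy}$ occurs, then by induction $h + e_{xv} + e_{vy}$ can be routed in $c + e_{xy}$. Discard the two paths serving the added demands. If a remaining path uses the added edge, replace that edge by the two discarded paths and shorten the resulting walk.
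\end{proof}

The real cone generated by $\cS$ is dual to the cone of pseudometrics, and it governs fractional routings. We recall this together with two other classical results; see \cite[Chapters 70 and 41]{Sch} and \cite[Section 7.3]{Die}. A \emph{$2$-tree} is a graph built from one edge by repeatedly joining a new vertex to both ends of an existing edge.

\begin{thm}\label{thm:known}
\begin{enumerate}
\item[(a)] Demands $h$ have a routing within capacities $c$ if and only if $\langle c-h, d \rangle \geq 0$ for every pseudometric $d$.
\item[(b)] A graph with at least two vertices is series-parallel if and only if it is a spanning subgraph of a $2$-tree. Gluing two series-parallel graphs along a common edge gives a series-parallel graph.
\item[(c)] Two matroids on a set $M$, with rank functions $\rk_1$ and $\rk_2$, have a common independent set of size $\min_{Y \subseteq M} \left( \rk_1(Y) + \rk_2(M \setminus Y) \right)$.
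\end{enumerate}
\end{thm}

The counterexample is assembled from two inequalities for the cut pseudometric $\delta_X(x,y) = e_{xy}[X]$. The first is the usual inequality for $K_{2,m}$, which underlies the lower bounds in \cite{LR, CSW}. The second keeps track of one more vertex.

\begin{lemma}\label{lem:valid}
Let $\delta = \delta_X$ and let $a, b, t, z_1, \ldots, z_m$ be vertices, not necessarily distinct. Put
$$ Q = \frac{1}{m^2} \sum_{i,j} \delta(z_i,z_j), \qquad g(x) = \frac{\delta(a,x) + \delta(a,t) - \delta(x,t)}{2}. $$
Then
\begin{align}
Q + \tfrac12 \delta(a,b) &\leq \frac1m \sum_i \big( \delta(a,z_i) + \delta(z_i,b) \big), \label{eq:first} \\
Q + \tfrac32 g(b) &\leq \frac2m \sum_i \big( g(z_i) + \delta(z_i,b) \big). \label{eq:second}
\end{align}
\end{lemma}

\begin{proof}
After complementing $X$ we may assume $a \notin X$. Then $g(x) = 1$ if $x,t \in X$, and $g(x) = 0$ otherwise. Let $f$ be the fraction of the $z_i$ in $X$, so that $Q = 2f(1-f) \leq \frac12$. Inequality \eqref{eq:first} reads $Q + \frac12 \leq 1$ if $b \in X$, and $Q \leq 2f$ if $b \notin X$. If $b,t \in X$, then \eqref{eq:second} reads $Q + \frac32 \leq 2$. Otherwise $g(b) = 0$, and the right side of \eqref{eq:second} is at least $2\min(f,1-f) \geq Q$.
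\end{proof}

Fix $m \geq 2$ and define a graph $\Gamma$ as follows. Take vertices $s, t, a_1, \ldots, a_m$ and complete $m$-ary trees $T_1, \ldots, T_m$ of height $6$, which share the root $t$ and otherwise consist of new vertices. Leaves have height $0$ and $t$ has height $6$. Join $a_i$ to $s$, to $t$, and to every leaf of $T_i$. A tree with one added vertex has no $K_4$ minor. So $\Gamma + st$ is series-parallel: glue $T_i + a_i$ to the triangle $s a_i t$ along $a_i t$, and glue these triangles along $st$.

We give the edges lengths, and we name the average of the unit vectors in each class of edges:
$$
\begin{array}{l|c|c}
\mbox{edges} & \mbox{length} & \mbox{average} \\ \hline
s a_i & 62 & A \\
a_i t & 62 & B \\
a_i x, \mbox{ with $x$ a leaf of $T_i$} & 1 & C \\
\mbox{tree edges between heights $j-1$ and $j$} & 2^{j-1} & E_j
\end{array}
$$
For $1 \leq j \leq 6$, choose at random an index $i$, a vertex of height $j$ in $T_i$, and two independent children $z,z'$ of that vertex in $T_i$. Let $Q_j$ be the expectation of $e_{zz'}$. Similarly, choose independently a leaf $x_i$ of each $T_i$ and two indices $i,i'$, and let $Q_0$ be the expectation of $e_{x_i x_{i'}}$. All choices are uniform, so each $Q_j$ has coordinate sum $1 - 1/m$. With $\theta = 3/4$, put
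$$ u^\Gamma = A + (1 - 2\theta^6) B + 2C + 2\sum_{j=1}^6 \theta^{j-1} E_j, \qquad h^\Gamma = Q_0 + \sum_{j=1}^6 \theta^{j-1} Q_j. $$
Both vectors are nonnegative, since $2\theta^6 = 729/2048$.

\begin{lemma}\label{lem:gadget}
For every set $X$ we have $(u^\Gamma - h^\Gamma - \frac12 e_{st})[X] \geq 0$.
\end{lemma}

\begin{proof}
Let $g_i$ be the function $g$ of Lemma \ref{lem:valid} for $a = a_i$. Let $G_j$ be the average of $g_i(x)$ over all $i$ and all $x$ of height $j$ in $T_i$. Since $g_i(t) = \delta(a_i,t)$, we have $G_6 = B[X]$. Apply \eqref{eq:second} to a vertex $b$ of height $j$ in $T_i$ and its children in $T_i$. Averaging gives
$$ Q_j[X] + 2\theta G_j \leq 2G_{j-1} + 2E_j[X]. $$
Multiply by $\theta^{j-1}$ and sum over $j$. The terms $G_1, \ldots, G_5$ cancel, leaving
\begin{equation}\label{eq:tree}
\sum_{j=1}^6 \theta^{j-1} Q_j[X] + 2\theta^6 B[X] \leq 2G_0 + 2\sum_{j=1}^6 \theta^{j-1} E_j[X].
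\end{equation}
For a leaf $x$ of $T_i$, the triangle inequality and the definition of $g_i$ give
$$ \delta(s,x) + \delta(x,t) \leq \delta(s,a_i) + \delta(a_i,t) + 2\delta(a_i,x) - 2g_i(x). $$
Apply \eqref{eq:first} with $(a,b) = (s,t)$ and with $z_i$ a random leaf of $T_i$. Taking expectations,
\begin{equation}\label{eq:top}
Q_0[X] + \tfrac12 \delta(s,t) \leq A[X] + B[X] + 2C[X] - 2G_0.
\end{equation}
The lemma is the sum of \eqref{eq:tree} and \eqref{eq:top}.
\end{proof}

In a graph with edge lengths $\ell$ and shortest path metric $d$, write $\vol(u) = \sum_{ab} u(ab)\ell(ab)$ and $\cost(h) = \langle h, d \rangle$. Adding up the lengths of the paths in a routing with congestion $K$ gives
\begin{equation}\label{eq:volume}
\cost(h) \leq K \vol(u).
\end{equation}

\begin{lemma}\label{lem:lengths}
Let $U = 148985/1024$ and $W = 2681/16$. In $\Gamma$ we have
$$ d(s,t) = 124, \qquad \vol(u^\Gamma) = U, \qquad \cost(h^\Gamma) \geq (1 - 1/m) W. $$
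The last bound remains true if $\Gamma$ is attached to another graph at $s$ and $t$.
\end{lemma}

\begin{proof}
A path from a leaf to $\{s,t\}$ either climbs through all the heights, which costs at least $1 + 2 + \cdots + 32 = 63$, or reaches $a_i$ and uses an edge of length $62$, which also costs at least $63$. So leaves of different trees are at distance at least $126$. It also follows that $d(a_i,t) = 62$ and $d(s,t) = 124$.

Let $z$ have height $j-1$. A path from $z$ can leave the subtree below $z$ by the edge to the parent of $z$, of length $2^{j-1}$, or by descending to a leaf and stepping to $a_i$, at cost at least $(2^{j-1} - 1) + 1$. No edge joins the subtrees of two siblings. Hence siblings of height $j-1$ are at distance at least $2^j$.

Since $\sum_{j=1}^6 \theta^{j-1} 2^j = 665/16$, we obtain
$$ \cost(h^\Gamma) \geq \Big( 1 - \frac1m \Big) \Big( 126 + \frac{665}{16} \Big), \qquad \vol(u^\Gamma) = 126 - 62 \cdot \frac{729}{2048} + \frac{665}{16}, $$
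and these are the stated values.
\end{proof}

Now we glue. Replacing every edge by a copy of a fixed graph is the recursion of \cite{LR, CSW}, where that graph is $K_{2,m}$.

\begin{prop}\label{prop:lower}
For all $m \geq 2$ and $n \geq 1$ there is a series-parallel instance with the cut condition in which every routing has congestion at least
$$ \Big( 1 - \frac1m \Big) \Big( 1 - \Big( \frac{62}{U} \Big)^n \Big) \frac{171584}{85497}. $$
\end{prop}

\begin{proof}
We allow rational $u$ and $h$, and clear denominators at the end. Suppose that $(u,h)$ satisfies the cut condition on a series-parallel graph with lengths $\ell$. Replace each edge $ab$ by a copy $\Gamma(ab)$ of $\Gamma$, with $s = a$ and $t = b$, and with lengths multiplied by $\ell(ab)/124$. The new graph is series-parallel by Theorem \ref{thm:known}(b), and distances between old vertices are unchanged. Put
$$ u' = \sum_{ab} 2u(ab)\, u^{\Gamma(ab)}, \qquad h' = h + \sum_{ab} 2u(ab)\, h^{\Gamma(ab)}. $$
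Then
$$ u' - h' = (u-h) + \sum_{ab} 2u(ab) \big( u^{\Gamma(ab)} - h^{\Gamma(ab)} - \tfrac12 e_{ab} \big), $$
so $(u',h')$ satisfies the cut condition by Lemma \ref{lem:gadget}. Lemma \ref{lem:lengths} gives
$$ \vol(u') = \frac{U}{62} \vol(u), \qquad \cost(h') \geq \cost(h) + \Big( 1 - \frac1m \Big) \frac{W}{62} \vol(u). $$
Start from one edge of capacity and length $1$, with no demand, and repeat this step $n$ times. The final volume is $(U/62)^n$. Summing a geometric series, the final cost is at least $(1 - 1/m) ( (U/62)^n - 1 ) W/(U - 62)$. Since $W/(U-62) = 171584/85497$, the result follows from \eqref{eq:volume}.
\end{proof}

We turn to the upper bounds. Fix a series-parallel instance $(u,h)$ with the cut condition. By Theorem \ref{thm:known}(b) we may add edges of capacity zero and assume that the graph is a $2$-tree $T$, grown from an edge $st$. If $v$ was joined to the ends of $ab$, we call $v$ a \emph{child} of $ab$. Edges are ordered pairs, and the two new edges are ordered as $av$ and $vb$.

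A \emph{node} is an edge $ab$ of $T$, or a child $v$ of an edge $ab$. In both cases its \emph{terminals} are $a$ and $b$. For each node $\nu$ define a vertex set $V_\nu$ and a family $\cL_\nu$ of subsets of $V_\nu$ by
\begin{align*}
V_{ab} &= \{a,b\} \cup \bigcup_v V_v, & \cL_{ab} &= \Big\{ \{b\} \cup \bigcup_v S_v : S_v \in \cL_v \Big\}, \\
V_v &= V_{av} \cup V_{vb}, & \cL_v &= \{ S \cup V_{vb} : S \in \cL_{av} \} \cup \cL_{vb},
\end{align*}
where the unions run over the children of $ab$. Let $V_\nu^\circ$ be $V_\nu$ without its terminals. Then $V_{av} \cap V_{vb} = \{v\}$, the sets $V_v^\circ$ of different children of an edge are disjoint, and no edge of $T$ joins $V_\nu^\circ$ to a vertex outside $V_\nu$.

Three facts follow by induction. Each $S \in \cL_\nu$ contains $b$ but not $a$. The family $\cL_\nu$ is closed under union and intersection. For an edge $xy$ of $T$ inside $V_\nu$ and $S \in \cL_\nu$, we have $e_{xy}[S] = 1_S(y) - 1_S(x)$. Consequently, if $z$ is supported on those pairs in $V_\nu$ that are edges of $T$ or contain a terminal, then $z[\,\cdot\,]$ is \emph{modular} on $\cL_\nu$:
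$$ z[S] + z[S'] = z[S \cup S'] + z[S \cap S']. $$

Let $u_\nu$ and $h_\nu$ be the restrictions of $u$ and $h$ to the pairs in $V_\nu$, with the pair of terminals omitted when $\nu$ is a vertex. Put $\sigma_\nu = u_\nu - h_\nu$. Let $N_\nu$ be the multiset containing one copy of $x$ for each unit of demand $xy$ with $x \in V_\nu^\circ$ and $y \notin V_\nu$. Copies in a multiset are always treated as distinct elements. The cut condition gives
\begin{equation}\label{eq:local}
|N_\nu \cap X| \leq \sigma_\nu[X] \quad \mbox{ for all } X \subseteq V_\nu^\circ,
\end{equation}
where the left side counts with multiplicity. An \emph{exit vector} for $\nu$ is a vector
$$ \lambda = \lambda^\circ + r e_{ab}, \qquad \lambda^\circ = \sum_{x \in N_\nu} e_{x\, \omega(x)}, $$
with each $\omega(x) \in \{a,b\}$ and $r \in \mathbb{Z}$. It selects a terminal for each demand that leaves $V_\nu$, and it puts an integer $r$ on the chord $ab$. Pushing demands to terminals in this way is a device of \cite{CSW}. A pair $(\lambda,\mu)$ of exit vectors is \emph{admissible} if
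\begin{equation}\label{eq:adm}
\lambda[S] \leq 3\sigma_\nu[S] \quad \mbox{ and } \quad \mu[S] \leq \lambda[S] + 2u_\nu[S] \quad \mbox{ for all } S \in \cL_\nu.
\end{equation}
Call $\nu$ \emph{good} if $5u_\nu - h_\nu - \mu \in \cS$ for every admissible pair. Here $\mu$ describes the routing that we build, while $\lambda$ certifies that there is room for it.

\begin{lemma}\label{lem:parallel}
If all the children of an edge $\nu = ab$ are good, then $\nu$ is good.
\end{lemma}

\begin{proof}
Sums over $v$ run over the children of $\nu$ and may be empty. Let $\lambda = \lambda^\circ + re_{ab}$ and $\mu = \mu^\circ + r'e_{ab}$ be admissible. Let $H$ be the multiset of unit demands that join the sets $V_v^\circ$ of two different children. Choose $S^* \in \cL_\nu$ minimizing
$$ \Phi(S) = 3\sum_v \sigma_v[S] - \lambda^\circ[S] - \sum_{xy \in H} e_{xy}[S]. $$
Send each end of a demand $xy \in H$ to the terminal on the side of the \emph{other} end. That is, $\omega(x) = b$ if $y \in S^*$ and $\omega(x) = a$ otherwise, and symmetrically for $\omega(y)$. Let $k$ be the number of demands in $H$ separated by $S^*$. These are exactly the ones with $\omega(x) \neq \omega(y)$.

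Let $\lambda_v^\circ$ consist of the terms of $\lambda^\circ$ with $x \in V_v^\circ$, together with $e_{x\, \omega(x)}$ for each end $x \in V_v^\circ$ of a demand in $H$. Define $\mu_v^\circ$ from $\mu^\circ$ in the same way, with the same added terms. Suppose that $S \in \cL_\nu$ differs from $S^*$ only inside $V_v^\circ$. Then $e_{xy}[S] = e_{x\, \omega(x)}[S]$ whenever $xy \in H$ and $x \in V_v^\circ$. So on such sets $\Phi(S)$ and $(3\sigma_v - \lambda_v^\circ)[S]$ differ by a constant, and therefore
$$ r_v := \min_{S \in \cL_v} (3\sigma_v - \lambda_v^\circ)[S] = (3\sigma_v - \lambda_v^\circ)[S^*]. $$
Put $\lambda_v = \lambda_v^\circ + r_v e_{ab}$ and $\mu_v = \mu_v^\circ + r'_v e_{ab}$, where
$$ r'_v := \min_{S \in \cL_v} (\lambda_v + 2u_v - \mu_v^\circ)[S]. $$
By construction $(\lambda_v, \mu_v)$ is admissible for $v$.

We have $\sum_v \lambda_v^\circ[S^*] = \lambda^\circ[S^*] + 2k$ and $\sigma_\nu[S^*] = \sum_v \sigma_v[S^*] + u(ab) - h(ab) - k$. So the first inequality of \eqref{eq:adm} at $S^*$ gives
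$$ \sum_v r_v \geq r + k - 3u(ab) + 3h(ab). $$
Let $S \in \cL_\nu$ be formed from sets attaining the minima $r'_v$. The terms coming from $H$ cancel in $\lambda_v^\circ - \mu_v^\circ$, so the second inequality of \eqref{eq:adm} at $S$ gives
$$ \sum_v r'_v = \sum_v r_v + \Big( \lambda^\circ - \mu^\circ + 2\sum_v u_v \Big)[S] \geq r' + k - 5u(ab) + 3h(ab). $$
Finally,
\begin{align*}
5u_\nu - h_\nu - \mu = {} & \sum_v (5u_v - h_v - \mu_v) \\
& + \sum_{xy \in H} \big( e_{x\, \omega(x)} + e_{\omega(x) \omega(y)} + e_{\omega(y)\, y} - e_{xy} \big) \\
& + \Big( \sum_v r'_v - r' - k + 5u(ab) - h(ab) \Big) e_{ab}.
\end{align*}
The last coefficient is a nonnegative integer, so every term lies in $\cS$.
\end{proof}

In the other lifting step we must decide which way each demand goes around a triangle.

\begin{lemma}\label{lem:series}
Let $v$ be a child of $ab$. If $av$ and $vb$ are good, then $v$ is good.
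\end{lemma}

\begin{proof}
Use the indices $1$ and $2$ for the nodes $av$ and $vb$. Call a pair $xy$ \emph{crossing} if $x \in V_1 \setminus \{v\}$ and $y \in V_2 \setminus \{v\}$. Then $u_v = u_1 + u_2$ and $h_v = h_1 + h_2 + h^\times$, with $h^\times$ supported on crossing pairs. Let $\pi_i$ be the linear map induced by sending every vertex outside $V_i$ to $v$. Thus $(\pi_1 z)[S] = z[S \cup V_2]$ for $S \in \cL_1$, and $(\pi_2 z)[S] = z[S]$ for $S \in \cL_2$.

Let $\lambda$ and $\mu = \mu^\circ + r'e_{ab}$ be admissible for $v$. Then $\pi_i(\lambda + h^\times)$ is an exit vector for node $i$, and by \eqref{eq:adm} it is at most $3\sigma_i$ on $\cL_i$. Raise the integer on its chord as far as this inequality allows, and call the result $\lambda_i$. So $\lambda_i[S] \leq 3\sigma_i[S]$ on $\cL_i$, with equality at some $S_i^*$.

For $S \in \cL_i$ let $Y \subseteq V_i^\circ$ be the symmetric difference of $S$ and $S_i^*$. Since $\delta_{S_i^*} - \delta_S \leq \delta_Y \leq \delta_{S_i^*} + \delta_S$, inequality \eqref{eq:local} gives
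$$ \lambda_i[S_i^*] - \lambda_i[S] \leq |N_i \cap Y| \leq \sigma_i[Y] \leq \sigma_i[S_i^*] + u_i[S] + h_i[S]. $$
Rearranging,
\begin{equation}\label{eq:room}
(\lambda_i + 2u_i)[S] \geq \sigma_i[S] + 2\sigma_i[S_i^*] \quad \mbox{ for all } S \in \cL_i.
\end{equation}

Put $w = \mu^\circ + h^\times$, so that $\pi_i w$ is also an exit vector for node $i$. Define
$$ F_i(S) = (\lambda_i + 2u_i - \pi_i w)[S], \qquad \tau_i = \min_{S \in \cL_i} F_i(S). $$
The second inequality of \eqref{eq:adm} shows that $\tau_i \geq r'$. The function $F_i$ is modular. Its parity is constant, because changing one terminal $\omega(x)$ in an exit vector changes the value on every $S$ by $\pm 1$. So $f_i = (F_i - \tau_i)/2$ is modular, takes integer values, and has minimum $0$.

Let $M$ be the multiset of crossing pairs in $w$. Put
$$ Z_1(S) = \{ xy \in M : x \in S \}, \qquad Z_2(S) = \{ xy \in M : y \notin S \}. $$
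Given $S_1 \in \cL_1$ and $S_2 \in \cL_2$, let $X = S_1 \cup (V_2 \setminus S_2)$, so that $v \in X \subseteq V_v^\circ$. Let $n(X)$ be the number of pairs in $M$ that lie in neither $Z_1(S_1)$ nor $Z_2(S_2)$, that is, that have both ends outside $X$. Then
$$ (\pi_1 w)[S_1] + (\pi_2 w)[S_2] = w[X] + 2n(X). $$
As $\mu^\circ[X] = |N_v \cap X|$, inequality \eqref{eq:local} for $v$ says that $w[X] \leq \sigma_1[S_1] + \sigma_2[S_2]$. In particular $\sigma_1[S_1^*] + \sigma_2[S_2^*] \geq 0$. Combining these facts with \eqref{eq:room} gives $F_1(S_1) + F_2(S_2) + 2n(X) \geq 0$, or
\begin{equation}\label{eq:minmax}
f_1(S_1) + f_2(S_2) + n(X) \geq -\tfrac12 (\tau_1 + \tau_2).
\end{equation}

For $Y \subseteq M$ define
$$ \rk_i(Y) = \min_{S \in \cL_i} \big( f_i(S) + |Y \setminus Z_i(S)| \big). $$
This function vanishes on the empty set and grows by $0$ or $1$ when an element is added. It is submodular, because $f_i$ is modular, $Z_i$ preserves or exchanges unions and intersections, and
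$$ |(Y \cup Y') \setminus (Z \cup Z')| + |(Y \cap Y') \setminus (Z \cap Z')| \leq |Y \setminus Z| + |Y' \setminus Z'|. $$
So $\rk_i$ is the rank function of a matroid. By Theorem \ref{thm:known}(c) and \eqref{eq:minmax}, there is a common independent set $R$ whose size $k$ satisfies $\tau_1 + \tau_2 + 2k \geq 0$. Independence means that $|R \cap Z_i(S)| \leq f_i(S)$ for all $S \in \cL_i$.

We send the pairs in $R$ through $a$ and $b$, and the other pairs in $M$ through $v$. This gives the exit vectors
\begin{align*}
\mu_1 &= \pi_1 w + \sum_{xy \in R} (e_{xa} - e_{xv}) + (\tau_1 + k) e_{av}, \\
\mu_2 &= \pi_2 w + \sum_{xy \in R} (e_{by} - e_{vy}) + (\tau_2 + k) e_{vb}.
\end{align*}
On $S \in \cL_i$ the sum over $R$ has the value $2|R \cap Z_i(S)| - k$. Hence
$$ (\lambda_i + 2u_i - \mu_i)[S] = 2f_i(S) - 2|R \cap Z_i(S)| \geq 0, $$
and $(\lambda_i,\mu_i)$ is admissible. Now
\begin{align*}
5u_v - h_v - \mu = {} & \sum_{i=1}^2 (5u_i - h_i - \mu_i) + \sum_{xy \in M \setminus R} (e_{xv} + e_{vy} - e_{xy}) \\
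& + \sum_{xy \in R} (e_{xa} + e_{ab} + e_{by} - e_{xy}) \\
& + (\tau_1 + k) e_{av} + (\tau_2 + k) e_{vb} - (r' + k) e_{ab}.
\end{align*}
The three sums lie in $\cS$. The last line is an integer vector on a triangle, and any two of its coordinates have a nonnegative sum. If one coordinate is $-c < 0$, the other two are at least $c$, so subtracting $c$ times a triangle vector leaves a nonnegative vector. Thus the last line lies in $\cS$ too.
\end{proof}

The last ingredient is an embedding. A metric on a triangle is a combination of three cuts, and we glue these combinations along the edges of $T$ in two ways. The first is a metric counterpart of the theorem on compliant demands in \cite{CSW}. The second is the conditionally independent gluing found in \cite{GNRS, CKR}.

\begin{lemma}\label{lem:embed}
Let $d$ be a shortest path metric on the $2$-tree $T$ that satisfies strict triangle inequalities on each triangle of $T$. There is a nonnegative combination $D$ of cut pseudometrics with $D \geq d$ on all pairs and $D = 3d$ on the edges of $T$.
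\end{lemma}

\begin{proof}
For a child $v$ of $ab$, define $\alpha, \beta, \xi > 0$ by
$$ d(a,b) = \alpha + \beta, \qquad d(a,v) = \alpha + \xi, \qquad d(v,b) = \beta + \xi. $$
For an edge $\nu = ab$ and $x \in V_\nu$, put $L = d(a,b)$ and define $p_x, q_x, \eta_x \geq 0$ by
$$ d(a,x) = \eta_x + p_x, \qquad d(b,x) = \eta_x + q_x, \qquad p_x + q_x = L. $$
Let $x \in V_{av}$ have parameters $p,q,\eta$ relative to $av$. A path from $x$ to $b$ passes through $a$ or $v$, so $d(x,b) = \eta + \min(p + \alpha + \beta,\, q + \beta + \xi)$. Hence its parameters relative to $ab$ are
\begin{equation}\label{eq:rec}
p' = (p - \xi)_+, \qquad \eta' = \eta + \min(p,\xi),
\end{equation}
where $c_+ = \max(c,0)$. The same holds on $V_{vb}$ with $q$ in place of $p$.

A \emph{gluing} consists of a measure $\sm_{ab}$ of mass $d(a,b)$ on $\cL_{ab}$ for each edge, and a measure $\sn_v$ of mass $\xi$ on subsets of $V_v^\circ$ for each child, subject to two conditions.
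\begin{itemize}
\item The measure $\sm_{av}$ is the image of $\sn_v$ under $X \mapsto X \cap V_{av}$, plus the image of $\sm_{ab}$, restricted to $v \in S$, under $S \mapsto S \cap V_{av}$.
\item The measure $\sm_{vb}$ is the image of $\sn_v$ under $X \mapsto V_{vb} \setminus X$, plus the image of $\sm_{ab}$, restricted to $v \notin S$, under $S \mapsto S \cap V_{vb}$.
\end{itemize}
The pseudometric of the gluing is
\begin{equation}\label{eq:glued}
\int \delta_S \, d\sm_\nu + \sum_{v \in V_\nu^\circ} \int \delta_X \, d\sn_v
\end{equation}
with $\nu = st$. By induction from $st$, its restriction to $V_\nu$ is given by \eqref{eq:glued} for every edge $\nu$. In particular it agrees with $d$ on edges. Relative to $\nu$, put
$$ \kappa_x = \sum_{v \in V_\nu^\circ} \sn_v(x \in X), \qquad f_x = \sm_\nu(x \in S)/L. $$
Call $xy$ \emph{parallel} at $\nu$ if $x$ and $y$ lie in the sets $V_v^\circ$ of different children of $\nu$. No set $X$ in \eqref{eq:glued} then contains both, so their distance in the gluing is
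\begin{equation}\label{eq:par}
\kappa_x + \kappa_y + \sm_\nu(S \mbox{ separates } x,y).
\end{equation}
Descending from $st$ shows that every pair is an edge of $T$, is parallel at some edge, or is crossing at some child.

\smallskip
\emph{The first gluing.} Let $S_\nu(\tau) = \{ x \in V_\nu : p_x > \tau \}$, and let $\sm_\nu$ be the image of Lebesgue measure on $(0,L)$ under this map. By \eqref{eq:rec}, the set $S_{ab}(\tau) \cap V_v$ is $S_{av}(\tau + \xi) \cup V_{vb}$ for $\tau < \alpha$, and $S_{vb}(\tau - \alpha)$ for $\tau > \alpha$. So we obtain a gluing by taking for $\sn_v$ the image of Lebesgue measure on $(0,\xi)$ under
$$ \tau \mapsto S_{av}(\tau) \cup \big( V_{vb} \setminus S_{vb}(\beta + \tau) \big). $$
Let $D_1$ be its pseudometric. By \eqref{eq:rec} and induction, $\kappa_x = \eta_x$. So a parallel pair has
\begin{equation}\label{eq:D1}
D_1(x,y) = \eta_x + \eta_y + |p_x - p_y|.
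\end{equation}
Let $xy$ be crossing at $v$. Take the parameters of $x$ relative to $av$ and those of $y$ relative to $vb$, and write $p = p_x$ and $q = q_y$. The measure $\sm_{ab}$ separates $x$ and $y$ with mass $\alpha + \beta - (p-\xi)_+ - (q-\xi)_+$. The set defining $\sn_v$ contains $x$ when $\tau < p$, and contains $y$ when $\tau \geq \xi - q$. Therefore
$$ D_1(x,y) = \eta_x + \eta_y + \alpha + \beta + \begin{cases} p + q & \mbox{ if } p + q \leq \xi, \\ 2\xi - p - q & \mbox{ otherwise.} \end{cases} $$
These two values are $d(x,a) + d(a,b) + d(b,y)$ and $d(x,v) + d(v,y)$. Thus $D_1 \geq d$ on crossing pairs.

\smallskip
\emph{The second gluing.} Define a random set $S_{ab} \in \cL_{ab}$ recursively. Independently for each child $v$, its part in $V_v$ is $S_{av} \cup V_{vb}$ with probability $\alpha/(\alpha+\beta)$, and $S_{vb}$ otherwise. Let $\sm_{ab}$ be $d(a,b)$ times its law. Let $\sn_v$ be $\xi$ times the law of $S_{av} \cup (V_{vb} \setminus S_{vb})$, with the two sets independent. This is a gluing; let $D_2$ be its pseudometric. We claim that for every edge $\nu$ and every $x \in V_\nu$, with the subscript $x$ omitted and $\Delta = Lf - p$,
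\begin{equation}\label{eq:inv}
\mbox{(i)} \quad 2\kappa + 2Lf(1-f) \geq \min(p,q), \qquad \mbox{(ii)} \quad 2\kappa \geq \frac{\Delta^2}{\max(p,q)}.
\end{equation}
At a terminal both sides of (i) and (ii) vanish. By symmetry it remains to pass from $av$ to $ab$ for $x \in V_{av}$. This changes $(L, p, f, \kappa)$ into
$$ \Big( \alpha + \beta, \ (p-\xi)_+, \ \frac{\alpha f}{\alpha+\beta}, \ \kappa + \xi f \Big). $$
We make the change in two continuous stages, always with $q = L - p$.

In the first stage, which lasts for time $\xi$, the number $f$ is fixed, $\kappa$ grows at rate $f$, $L$ falls at rate $1$, and $p$ falls at rate $1$ until it reaches $0$. The left side of (i) has derivative $2f^2$, and the right side does not increase. The left side of (ii) has derivative $2f$. When $p = 0$ its right side is $Lf^2$, which does not increase. When $p > 0$, the number $q$ is constant and $\Delta = qf - p(1-f)$ has derivative $1-f$. The right side of (ii) then has derivative
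$$ \frac{2\Delta(1-f)}{q} \leq 2f \quad \mbox{ if } p < q, \qquad \Big( \frac{qf}{p} \Big)^2 - (1-f)^2 \leq 2f \quad \mbox{ if } p > q. $$
So both inequalities persist.

In the second stage $p$, $\kappa$ and $P = Lf$ are fixed, and $q$ grows by $\beta$ from its current value $q_0$. Since $\Delta$ is fixed, (ii) persists. The left side of (i) is $\varphi(q) = 2\kappa + 2P - 2P^2/(p+q)$, which is concave and nondecreasing. This settles the case $q_0 \geq p$. If $q_0 < p$, then $\varphi(q_0) \geq q_0$ by (i), and $\varphi(p) = 2\kappa + p - \Delta^2/p \geq p$ by (ii). Hence $\varphi(q) \geq \min(p,q)$ for all $q \geq q_0$. This proves \eqref{eq:inv}.

For a parallel pair the events $x \in S$ and $y \in S$ are independent. So the last term of \eqref{eq:par} is $L(f_x + f_y - 2f_xf_y) \geq Lf_x(1-f_x) + Lf_y(1-f_y)$, and (i) gives
$$ 2D_2(x,y) \geq \min(p_x,q_x) + \min(p_y,q_y). $$
Together with \eqref{eq:D1}, this shows that
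\begin{align*}
d(x,y) &\leq \eta_x + \eta_y + \min(p_x + p_y,\, q_x + q_y) \\
&= \eta_x + \eta_y + |p_x - p_y| + 2\min(p_x,p_y,q_x,q_y) \\
&\leq D_1(x,y) + 2D_2(x,y).
\end{align*}
Hence $D = D_1 + 2D_2$ has the required properties.
\end{proof}

It remains to collect the four bounds.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Letting $m$ and $n$ tend to infinity in Proposition \ref{prop:lower} gives $\gamma \geq 171584/85497$.

Next take an instance from Proposition \ref{prop:lower} that has no routing with congestion $2$. Replace each edge $ab$ by $u(ab)$ paths of two edges, through new vertices, and give every edge capacity $1$. The graph is still series-parallel and the cut condition still holds. An integral routing with congestion less than $3$ would use each edge at most twice, and so would give a routing of the original instance with congestion $2$. Thus $\gZ \geq 3$.

Now let $(u,h)$ be an instance with the cut condition on a $2$-tree $T$. By Lemmas \ref{lem:parallel} and \ref{lem:series} and induction, starting from the edges without children, every node is good. For the node $st$ the multiset $N_{st}$ is empty, and the cut condition shows that $\lambda = \mu = 0$ is admissible. So $5u - h \in \cS$, and Lemma \ref{lem:semigroup} gives $\gZ \leq 5$.

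Finally, let $d_0$ be a pseudometric and let $\varepsilon > 0$. Let $d$ be the shortest path metric of $T$ with edge lengths $d_0 + \varepsilon$. Then $d \geq d_0$ on all pairs and $d = d_0 + \varepsilon$ on edges, so Lemma \ref{lem:embed} applies. Using the cut condition in the middle step,
$$ \langle h, d_0 \rangle \leq \langle h, D \rangle \leq \langle u, D \rangle = 3 \langle u, d \rangle. $$
Letting $\varepsilon \to 0$ gives $\langle 3u - h, d_0 \rangle \geq 0$. By Theorem \ref{thm:known}(a), $\gamma \leq 3$.
\end{proof}

\section{Further Directions}

Theorem \ref{thm:main} settles Question \ref{ques:two}, but it leaves an interval for each gap. The graph $\Gamma$ was chosen to be easy to check, and the effect that it exploits is small.

\begin{ex}
Build $\Gamma$ from trees of height $k \geq 3$, with the length $62$ replaced by $2^k - 2$. The same proofs apply, and the constant in Proposition \ref{prop:lower} becomes
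$$ 2 + \frac{2 - 8(3/4)^k}{2^k + 2(3/2)^k - 4 + 4(3/4)^k}. $$
This exceeds $2$ exactly when $k \geq 5$. For $k = 6$, the values $m = 400$ and $n = 10$ give a specific instance that needs congestion greater than $2.001$. \qed
\end{ex}

\begin{pr}
Determine $\gamma$, and find a small series-parallel metric whose $L_1$ distortion is greater than $2$.
\end{pr}

The reduction to unit capacities in the proof of Theorem \ref{thm:main} shows that if congestion $K$ always suffices for integral routings, then so does $\lfloor K \rfloor$. Hence $\gZ$ is $3$, $4$ or $5$. Our bound arises as $3 + 2$, where the first summand is spent in Lemma \ref{lem:parallel} and the second in Lemma \ref{lem:series}. We know of no instance that needs both in full.

\begin{ques}
Is $\gZ = 3$?
\end{ques}

The lower bound for planar graphs still comes from series-parallel examples. However, the argument of Proposition \ref{prop:lower} applies to any valid inequality with a demand on $st$, and it preserves planarity whenever $\Gamma + st$ is planar.

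\begin{pr}
Decide whether the flow-cut gap of planar graphs is strictly larger than $\gamma$.
\end{pr}

\end{document}
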